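\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{H\"older regularity of spectral measures on graphs with a free quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a power-law Wegner estimate, with no regularity assumption on the disorder, for Cayley graphs which project onto a regular tree of degree at least three. Adding any bounded non-constant i.i.d.\ potential, for example a Bernoulli potential, makes the density of states H\"older continuous. This holds at all energies and all disorder strengths, in the presence of an arbitrary bounded invariant background potential and magnetic field. It applies to the standard Cayley graphs of surface groups and non-abelian right-angled Artin groups, to the hyperbolic tilings $\{4,q\}$ with $q\geq6$, and to the product of such a tree with any Cayley graph. Under a condition on centralizers, the estimate holds without disorder. An example shows that a free quotient alone is not enough. The proof applies a star--edge entropy inequality to a spectral projection at all scales.
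\end{abstract}

\section{Introduction}

This paper concerns the expected spectral measure $\mu$ of a local self-adjoint operator on a Cayley graph. Extending the Craig--Simon theorem \cite{CS} and the monotone labelling method of \cite{BSV}, Bordenave \cite{B} showed that a suitable homomorphism from the group onto $\dZ$ forces $\mu(I)=O(1/\ln(1/|I|))$ for short intervals $I$. He asked whether richer structures, and in particular homomorphisms onto free groups, can be used to say more. We answer this question for free quotients: under explicit and mild hypotheses, they give
$$\mu(I)=O(|I|^{\gamma})$$
for some $\gamma>0$. Our geometric condition is the following.

\begin{definition}\label{def:branch}
Let $\Gamma$ be a group with unit $\ee$ and finite symmetric generating set $S$ (which may contain $\ee$). Let $A=A^{-1}\subset S$ have $d\geq3$ elements. We say that $(\Gamma,S)$ is {\em $A$-branching} if there is a homomorphism $\phi$ from $\Gamma$ onto a group $F$ such that $\phi$ is trivial on $S\setminus A$, is injective on $A$, and the Cayley graph of $(F,\phi(A))$ is the $d$-regular tree.
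\end{definition}

Thus $F$ is a free product of copies of $\dZ$ and $\dZ_2$. The analogous condition with $A=\{a,a^{-1}\}$ and $F=\dZ$ is the $(a,1)$-indicability of \cite{B}. Every finitely generated group which maps onto the free group $F_2$ has a branching generating set. The following groups are branching for their usual generators.
\begin{itemize}
\item Fundamental groups of closed orientable surfaces of genus at least two, with $A=\{a_1^{\pm1},a_2^{\pm1}\}$.
\item Even Artin groups in which some pair of generators has no relation. This includes all non-abelian right-angled Artin groups.
\item Right-angled Coxeter groups with three pairwise non-commuting generators. Their Cayley graphs include the tilings of the hyperbolic plane with $q\geq6$ squares at each vertex.
\item The product of a branching group with any finitely generated group, for example $F_2\times\dZ^m$.
\end{itemize}

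\paragraph{Invariant random operators.}
Consider a random self-adjoint operator on $\ell^2(\Gamma)$ of the form
\begin{equation}\label{eq:P}
Pf(x)=\sum_{g\in S}p_g(x)f(g^{-1}x).
\end{equation}
We call it {\em right-invariant} if the law of $(p_g(xy))_{g\in S,x\in\Gamma}$ does not depend on $y\in\Gamma$. Its expected spectral measure, or density of states, is $\mu_P(I)=\dE\langle\delta_\ee,\IND_I(P)\delta_\ee\rangle$. Here is our main result.

\begin{theorem}\label{th:anderson}
Let $(\Gamma,S)$ be $A$-branching. Let $P_0$ be a right-invariant operator such that $|p_a(x)|=t_a\geq p_*>0$ for all $a\in A$ and $x\in\Gamma$, where the $t_a$ are constants. Let $(V_x)_{x\in\Gamma}$ be i.i.d.\ real variables of variance $\sigma^2>0$, independent of $P_0$. Assume that $\|P_0\|+|V_\ee|\leq K$ almost surely. Then $P=P_0+V$ satisfies, for every interval $I$,
$$\mu_P(I)\leq C\,(|I|/K)^{\gamma},$$
where $C,\gamma>0$ depend only on $d$, $p_*/K$ and $\sigma/K$.
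\end{theorem}

When $P_0$ is the adjacency operator, $P$ is the Anderson model. The theorem also allows $P_0$ to contain a potential, magnetic phases, and a percolation on the edges outside $A$, with arbitrary correlations. The constants do not depend on the kernel of $\phi$.

If the law of $V_\ee$ has a bounded density or is H\"older continuous, such bounds follow from Wegner's argument \cite{W,CKM}. That argument gives nothing for atomic laws. On $\dZ$, H\"older continuity for such laws comes from products of random matrices \cite{LP,CKM}, and it fails for general ergodic potentials \cite{GK}. In higher dimensions, the proofs of localization for Bernoulli potentials use weaker Wegner estimates near the spectral edge, based on unique continuation and Sperner's lemma, see \cite{BK,DS,LLZ}. For recent work on delocalization on a hyperbolic tiling, see \cite{BO}. We know of no published power bound at all energies for a Bernoulli potential on the one-ended graphs listed above.

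\paragraph{Operators in group algebra.}
The disorder can be replaced by a condition on the group. We say that $P$ is a {\em factor of i.i.d.} if its weights are an equivariant measurable function of i.i.d.\ variables indexed by $\Gamma$. Every $p=p^*\in\dC[\Gamma]$ supported on $S$ is an example. So is independent percolation on the edges outside $A$.

\begin{theorem}\label{th:group}
Let $(\Gamma,S)$ be $A$-branching, and assume that every $g\in\ker\phi\setminus\{\ee\}$ has an amenable centralizer in the subgroup generated by $A$. Let $P$ be a factor of i.i.d.\ with $\|P\|\leq K$, such that $p_a(x)=p_a$ is a constant of modulus at least $p_*>0$ for each $a\in A$. Then, for every interval $I$,
$$\mu_P(I)\leq C\,(|I|/K)^{\gamma},$$
where $C,\gamma>0$ depend only on $d$ and $p_*/K$.
\end{theorem}

The condition on centralizers is automatic in torsion-free hyperbolic groups. By \cite{Se}, it also holds in a right-angled Artin group when $A=\{a^{\pm1},b^{\pm1}\}$ for two non-adjacent generators without a common neighbour. For $p\in\dC[\Gamma]$, the conclusion implies that $p-\lambda$ has positive Novikov--Shubin invariant, uniformly in $\lambda\in\dR$. For free groups, positivity is due to Sauer \cite{Sa}, and H\"older bounds for polynomials in free variables can be found in \cite{BM}.

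One cannot take $\sigma=0$ in Theorem \ref{th:anderson} or drop the condition on centralizers in Theorem \ref{th:group}.

\begin{theorem}\label{th:example}
There are a branching pair $(\Gamma,S)$ with $F=F_2$, an element $p=p^*\in\dC[\Gamma]$ with support $S$, and $c>0$, such that for all small $\epsilon>0$,
$$\mu_p([-\epsilon,\epsilon])\geq \frac{c}{(\ln(1/\epsilon))^3}.$$
\end{theorem}

The example adapts Dyson's singularity, which was realized in lamplighter groups in \cite{KV}. By Theorem \ref{th:anderson}, an arbitrarily weak Bernoulli potential restores H\"older continuity for this operator.

\paragraph{Proof overview.}
Let $\Pi$ be the spectral projection of a short interval. We restrict it to the fibres of $\phi$ above a vertex, an edge or a star of the tree, and count singular values larger than $r$. The branching of the tree gives a lower bound for the star in terms of its edges. The eigenvalue equation and the vanishing of the current through an edge give upper bounds. These bounds can be nearly tight only if the operator has an approximate bipartite substructure, which we call an obstacle. In the absence of obstacles, an integrated count decreases by a fixed factor each time $r$ is multiplied by a constant, and a power law follows. Finally, the spectral gap of Bernoulli shifts shows that an obstacle is almost independent of $V$, which is incompatible with $\sigma>0$.

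The lower bound is a log-determinant version of the star--edge entropy inequality of Backhausz and Szegedy \cite{BS1}, itself related to Bowen's $f$-invariant \cite{Bo}. They combined it with the eigenvalue equation in \cite{BS2} to study almost eigenvectors of random regular graphs. Dimension counts on trees go back to Linnell \cite{L}, and our obstacles are approximate, balanced versions of the structures which carry point spectrum on trees \cite{A}. What we add is the use of these ideas across scales, for infinite fibres, to bound the mass of intervals.

\paragraph{Some perspectives.}
We do not prove absolute continuity, which is the other question raised in \cite{B}, and our exponent is far from optimal. We expect the density of states of the Anderson model to be bounded on all the graphs above. The method says nothing about $\dZ^m$, since it uses $d\geq3$ in an essential way.

\paragraph{Organization of the paper.}
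Section \ref{sec:frame} introduces the operator algebras. Section \ref{sec:entropy} proves a general criterion for H\"older regularity. Section \ref{sec:appl} proves the three theorems.

\section{Invariant operators and their fibres}\label{sec:frame}

Throughout, $(\Gamma,S)$ is $A$-branching. We identify $A$ with $\phi(A)$ and write $\ee$ also for the unit of $F$. The edges of the tree $F$ are the pairs $\{v,av\}$ with $a\in A$, so right translations are automorphisms. The relations $aa^{-1}=\ee$ give a presentation of $F$. Hence $\phi$ restricts to an isomorphism from the subgroup $\langle A\rangle\subset\Gamma$ onto $F$.

\paragraph{Three algebras.}
Let $\Gamma$ act on a standard probability space $(\Omega,\dP)$, preserving $\dP$. For a right-invariant operator, one can take the space of arrays with the shift $(g\omega)(x)=\omega(xg)$. An essentially bounded random operator $T$ on $\ell^2(\Gamma)$ is {\em covariant under $g$} if $T_{g\omega}(x,y)=T_\omega(xg,yg)$.

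Let $\cM$ be the von Neumann algebra of operators covariant under $\Gamma$. It has the tracial state $\tau(T)=\dE\, T(\ee,\ee)$. We set $\|T\|_2=\tau(T^*T)^{1/2}$, and $\|T\|$ is the operator norm.

Let $\cN\supset\cM$ be the algebra of operators covariant under $\ker\phi$. Choose $x_v\in\phi^{-1}(v)$ for each $v\in F$. Then
$$\Tr T=\sum_{v\in F}\dE\, T(x_v,x_v)$$
is a faithful normal semifinite trace on $\cN$. For $W\subset F$, let $1_W\in\cN$ be the projection onto $\ell^2(\phi^{-1}(W))$, and write $1_v=1_{\{v\}}$. We have $\Tr 1_W=|W|$. As $\ker\phi$ is normal, the formula
\begin{equation}\label{eq:theta}
\theta_g(T)_\omega(x,y)=T_{g\omega}(xg^{-1},yg^{-1})
\end{equation}
defines a trace-preserving automorphism of $\cN$. It fixes $\cM$ pointwise and sends $1_W$ to $1_{W\phi(g)}$.

Finally, the {\em fibre algebra} $\cB$ consists of the elements of $\cM$ which commute with every $1_v$. For $T\in\cB$ we have $\Tr(1_vT)=\tau(T)$. The map $T\mapsto T(\ee,\cdot)$ identifies $L^2(\cB,\tau)$ with $L^2(\Omega)\otimes\ell^2(\ker\phi)$.

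The operators of Theorems \ref{th:anderson} and \ref{th:group} can be written as
\begin{equation}\label{eq:dec}
P=h+\sum_{a\in A}t_aU_a,\qquad h=\sum_{v\in F}1_vP1_v\in\cB,
\end{equation}
where $t_a=|p_a(x)|$ and $U_af(x)=t_a^{-1}p_a(x)f(a^{-1}x)$. The $U_a\in\cM$ are unitary, $U_{a^{-1}}=U_a^*$, and $U_a1_v=1_{av}U_a$. In particular, they normalize $\cB$.

\paragraph{Counting singular values.}
We recall some standard facts, see \cite{FK}. For projections $z,q\in\cN$,
\begin{equation}\label{eq:meet}
\Tr z>\Tr q\quad\Longrightarrow\quad z\wedge(1-q)\neq0,
\end{equation}
and the same holds in $(\cB,\tau)$. For $T\in\cN$, let $\rk T$ be the trace of its support projection, and let $m(T;r)=\Tr\IND_{(r,\infty)}(|T|)$ for $r>0$. Then $m(T;r)=m(T^*;r)$, and \eqref{eq:meet} gives
\begin{equation}\label{eq:minmax}
m(T;r)=\min\{\rk T' : T'\in\cN,\ \|T-T'\|\leq r\}.
\end{equation}

\section{An entropy criterion for H\"older regularity}\label{sec:entropy}

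In this section, $P$ is a self-adjoint operator of the form \eqref{eq:dec} with $\|P\|\leq1$ and $t_a\geq p_*>0$. Then $\|h\|\leq1$ and $t_a\leq1$. We fix $\lambda\in[-1,1]$.

\begin{definition}\label{def:obst}
A {\em $\delta$-obstacle at $\lambda$} is a pair of projections $k,n\in\cB$, with $k\neq0$, such that the quantities
$$\|U_a^*kU_a-n\|_2\quad(a\in A),\qquad \|kn\|_2,\qquad \|(1-n)(h-\lambda)k\|_2$$
are all at most $\delta\|k\|_2$.
\end{definition}

For $\delta=0$, this says that $P-\lambda$ maps the range of $k$ into an orthogonal subspace of the same dimension, and that both subspaces split along the fibres.

\begin{theorem}\label{th:crit}
Let $0<\delta\leq1$. If there is no $\delta$-obstacle at $\lambda$, then
$$\mu_P([\lambda-\epsilon,\lambda+\epsilon])\leq C\epsilon^\gamma\qquad\text{for all }0<\epsilon\leq1,$$
where $C,\gamma>0$ depend only on $d$, $p_*$ and $\delta$.
\end{theorem}

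For the rest of the section, we set
$$\Pi=\IND_{[\lambda-\epsilon,\lambda+\epsilon]}(P),\qquad X=\sum_{v\in F}1_v\Pi1_v\in\cB.$$
Thus $\|\Pi(P-\lambda)\|\leq\epsilon$, $0\leq X\leq1$, and $\tau(X)$ is the mass to be estimated. Let $\St=\{\ee\}\cup A$ be the star of $\ee$ in the tree.

\paragraph{Entropy inequalities.}
For a finite set $W\subset F$ and $r,t>0$, let $m_W(r)=m(\Pi1_W;r)$ and
\begin{equation}\label{eq:H}
H_W(t)=\frac12\Tr\ln\left(1+t^{-2}1_W\Pi1_W\right)=\int_0^\infty m_W(r)\,\frac{r\,dr}{r^2+t^2}.
\end{equation}
We abbreviate the vertex, edge and star entropies by
$$H_{\rm v}=H_{\{\ee\}},\qquad H_{\rm ed}=\frac1d\sum_{a\in A}H_{\{\ee,a\}},\qquad H_{\rm st}=H_{\St}.$$

\begin{lemma}\label{le:entropy}
For all $t>0$ and $L\geq1$,
\begin{align}
\tfrac d2\,H_{\rm ed}(t)&\leq H_{\rm st}(t),\label{eq:staredge}\\
\tfrac1d\textstyle\sum_{a\in A}H_{\St\setminus\{a\}}(t)&\leq(d-1)H_{\rm ed}(t)-(d-2)H_{\rm v}(t),\label{eq:submod}\\
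H_{\rm ed}(t)-H_{\rm ed}(Lt)&\leq2\big(H_{\rm v}(t)-H_{\rm v}(Lt)\big).\label{eq:pinch}
\end{align}
\end{lemma}

\begin{proof}
Let $Q_W=\frac12\ln(1+t^{-2}\Pi1_W\Pi)\geq0$, so that $\Tr Q_W=H_W(t)$. The logarithm is operator monotone, hence $Q_{\St}\geq Q_{\{\ee,a\}}$. Let $T_a\subset F$ be the component of $a$ in the tree deprived of the edge $\{\ee,a\}$. The sets $T_a$ are disjoint, so
$$H_{\rm st}(t)\geq\sum_{a\in A}\Tr(1_{T_a}Q_{\St})\geq\sum_{a\in A}c_a,\qquad c_a=\Tr(1_{T_a}Q_{\{\ee,a\}}).$$
Right translation by $a^{-1}$ sends $\{\ee,a\}$ to $\{\ee,a^{-1}\}$ and $F\setminus T_a$ to $T_{a^{-1}}$. Applying \eqref{eq:theta}, we get $c_a+c_{a^{-1}}=H_{\{\ee,a\}}(t)$. Summing over $a$ gives \eqref{eq:staredge}.

Next, $2H_W(t)$ is the logarithm of the Fuglede--Kadison determinant of the compression of $1+t^{-2}\Pi$ to $1_W$. For $v\notin W$, block factorization shows that $2(H_{W\cup\{v\}}-H_W)$ is the trace of the logarithm of the Schur complement on $1_v$. By its variational formula, this Schur complement decreases when $W$ grows. If $\ee\in W$ and $b\in A\setminus W$, we therefore have $H_{W\cup\{b\}}-H_W\leq H_{\{\ee,b\}}-H_{\rm v}$. Adding the neighbours of $\ee$ one at a time,
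$$H_{\St\setminus\{a\}}\leq\sum_{b\in A\setminus\{a\}}H_{\{\ee,b\}}-(d-2)H_{\rm v}.$$
Averaging over $a$ gives \eqref{eq:submod}.

Finally, the function $f(x)=\frac12\ln(1+x/t^2)-\frac12\ln(1+x/(Lt)^2)$ is concave on $[0,\infty)$ and vanishes at $0$. So $T\mapsto\Tr f(T)$ is concave on positive operators supported on $1_W$, where $W=\{\ee,a\}$. The operator $1_\ee\Pi1_\ee+1_a\Pi1_a$ is the average of $1_W\Pi1_W$ and its conjugate by $1_\ee-1_a$. Hence $\Tr f(1_W\Pi1_W)\leq2\tau(f(X))$, which gives \eqref{eq:pinch}.
\end{proof}

\paragraph{The eigenvalue equation.}
Set
$$\kappa=\frac{\delta^2p_*^2}{16},\qquad L=\frac{10d}{\kappa p_*}.$$
For $r>0$, define the following elements of $\cB$:
$$k=\IND_{(r^2,\infty)}(X),\qquad \Theta=\sum_{a\in A}t_a^2U_a^*kU_a+(h-\lambda)k(h-\lambda),\qquad n=\IND_{(\kappa^2,\infty)}(\Theta).$$
Define also the numbers
$$u(r)=\tau(k)=m_{\{\ee\}}(r),\qquad \alpha(r)=\tau(n)-u(r),\qquad \beta_a(r)=\tau\big(\IND_{(\kappa,\infty)}(|kU_ak|)\big).$$
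The functions $u$, $u+\alpha$ and $\beta_a$ are non-increasing in $r$, hence measurable. Since $\Theta\geq p_*^2U_a^*kU_a$ and $\kappa<p_*$, \eqref{eq:meet} gives $\alpha(r)\geq0$. By the definition of $k$, we have $\|\Pi1_v(1-k)\|\leq r$ for every $v$, and thus
\begin{equation}\label{eq:low}
\|\Pi1_W(1-k)\|\leq r\sqrt{|W|}.
\end{equation}

\begin{lemma}\label{le:eigen}
For $r\geq\sqrt\epsilon$ and $a\in A$,
\begin{align}
m_{\St}(Lr)&\leq m_{\St\setminus\{a\}}(r),\label{eq:P1}\\
m_{\St}(Lr)&\leq d\,u(r)-\alpha(r),\label{eq:P2}\\
m_{\{\ee,a\}}(Lr)&\leq2u(r)-\beta_a(r).\label{eq:P3}
\end{align}
The right-hand sides are non-negative for all $r>0$.
\end{lemma}

\begin{proof}
Note that $\epsilon\leq r$ and that $(P-\lambda)1_\ee=1_{\St}(P-\lambda)1_\ee$.

For \eqref{eq:P1}, we solve the eigenvalue equation for the fibre above $a$. Let $W=\St\setminus\{a\}$. Since $1_aP1_\ee=t_aU_a1_\ee$,
$$\Pi1_a=t_a^{-1}\big(\Pi(P-\lambda)1_\ee-\Pi1_W(P-\lambda)1_\ee\big)U_a^*.$$
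Therefore $\Pi1_{\St}=\Pi1_WY+Z$ with $\|Y\|\leq1+2/p_*$ and $\|Z\|\leq\epsilon/p_*$. If $\|\Pi1_W-T'\|\leq r$, then $\|\Pi1_{\St}-T'Y\|\leq4r/p_*\leq Lr$. We conclude by \eqref{eq:minmax}.

For \eqref{eq:P2}, we count the equations seen by the projection $q=k1_{\St}$, whose trace is $(d+1)u(r)$. The operator $R=k(P-\lambda)1_\ee$ satisfies $R=qR$ and $R^*R=\Theta1_\ee$. By \eqref{eq:low},
$$\|\Pi R\|\leq\|\Pi(P-\lambda)\|+\|\Pi1_{\St}(1-k)\|\,\|P-\lambda\|\leq\epsilon+2r\sqrt{d+1}.$$
The operator $R\,\Theta^{-1/2}n$ is a partial isometry. Its final projection $q'\leq q$ has trace $\tau(n)$, and $\|\Pi q'\|\leq\|\Pi R\|/\kappa$. Using \eqref{eq:low} again,
$$\|\Pi1_{\St}-\Pi(q-q')\|\leq r\sqrt{d+1}+\frac{\epsilon+2r\sqrt{d+1}}{\kappa}\leq Lr.$$
Since $\Tr(q-q')=d\,u(r)-\alpha(r)$, we get \eqref{eq:P2}.

For \eqref{eq:P3}, let $W=\{\ee,a\}$ and consider the current through this edge,
$$J=i[P,1_{T_a}]=i(1_\ee P1_a-1_aP1_\ee).$$
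We have $J=1_WJ1_W$, $\|J\|\leq1$, and $\|\Pi J\Pi\|=\|\Pi[P-\lambda,1_{T_a}]\Pi\|\leq2\epsilon$. Now put $q=k1_W$, of trace $2u(r)$. The self-adjoint operator $qJq$ is off-diagonal, with lower block $-it_a1_akU_ak1_\ee$. Hence $q'=\IND_{(\kappa t_a,\infty)}(qJq)\leq q$ has trace $\beta_a(r)$.

Suppose that \eqref{eq:P3} fails. Apply \eqref{eq:meet} to $\IND_{(L^2r^2,\infty)}(\Pi1_W\Pi)$ and $q-q'$. We obtain a unit vector $\zeta\in L^2(\Omega;\ell^2(\Gamma))$ with
$$\Pi\zeta=\zeta,\qquad\|1_W\zeta\|\geq Lr,\qquad(q-q')\zeta=0.$$
Write $1_W\zeta=\zeta_1+\zeta_2$ with $\zeta_1=q'\zeta$ and $\zeta_2=(1-k)1_W\zeta$. By \eqref{eq:low}, $\|\zeta_2\|\leq2r$, so $\|\zeta_1\|\geq(L-2)r$. As $\kappa p_*(L-2)\geq5$,
$$2r^2\geq2\epsilon\geq\langle\zeta,J\zeta\rangle\geq\kappa p_*\|\zeta_1\|^2-4r\|\zeta_1\|-4r^2\geq r\|\zeta_1\|-4r^2\geq(L-6)r^2.$$
This contradicts $L\geq30$.

The projections $q'\leq q$ above are defined for every $r>0$, which gives the last assertion.
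\end{proof}

\begin{lemma}\label{le:slack}
If there is no $\delta$-obstacle at $\lambda$, then for all $r>0$,
$$\alpha(r)+\frac1d\sum_{a\in A}\beta_a(r)\geq\kappa\,u(r).$$
\end{lemma}

\begin{proof}
Suppose not, and drop $r$ from the notation. Then $u>0$, $\alpha<\kappa u$, and $\beta_b<\kappa u$ for some $b\in A$. Put $k_a=U_a^*kU_a$. From $(1-n)\Theta(1-n)\leq\kappa^2$, we get $\|(1-n)k_a\|\leq\kappa/p_*$ and $\|(1-n)(h-\lambda)k\|\leq\kappa$. Both operators have support of trace at most $u$, so
$$\|(1-n)k_a\|_2^2\leq\kappa^2u/p_*^2\leq\kappa u,\qquad\|(1-n)(h-\lambda)k\|_2^2\leq\kappa^2u.$$
It follows that
$$\|n-k_a\|_2^2=\alpha+2\|(1-n)k_a\|_2^2\leq3\kappa u.$$
Moreover $\|kk_b\|_2^2=\|kU_bk\|_2^2\leq\beta_b+\kappa^2u\leq2\kappa u$, and therefore $\|kn\|_2\leq4\sqrt{\kappa u}$. Since $4\sqrt\kappa\leq\delta$, the pair $(k,n)$ is a $\delta$-obstacle.
\end{proof}

\paragraph{Iteration over scales.}

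\begin{proof}[Proof of Theorem \ref{th:crit}]
Let $t\geq\epsilon^{1/4}$ and $\nu(dr)=r\,dr/(r^2+t^2)$. Set
$$\bar\alpha=\int\alpha\,d\nu,\qquad\bar\beta=\frac1d\sum_{a\in A}\int\beta_a\,d\nu,\qquad\Delta=H_{\rm v}(t)-H_{\rm v}(Lt)\geq0,\qquad\eta=d\sqrt\epsilon.$$
We integrate Lemma \ref{le:eigen} against $\nu$. By \eqref{eq:H}, $\int m_W(Lr)\,\nu(dr)=H_W(Lt)$. For $r<\sqrt\epsilon$, each inequality of that lemma fails by at most $d+1$, and $\nu([0,\sqrt\epsilon])\leq\sqrt\epsilon/2$. So the error is at most $\eta$. Together with \eqref{eq:staredge} and \eqref{eq:submod}, this gives
\begin{align}
\tfrac d2H_{\rm ed}(Lt)&\leq(d-1)H_{\rm ed}(t)-(d-2)H_{\rm v}(t)+\eta,\label{eq:I1}\\
\tfrac d2H_{\rm ed}(Lt)&\leq d\,H_{\rm v}(t)-\bar\alpha+\eta,\label{eq:I2}\\
H_{\rm ed}(Lt)&\leq2H_{\rm v}(t)-\bar\beta+\eta.\label{eq:I3}
\end{align}
By \eqref{eq:pinch}, $H_{\rm ed}(t)\leq H_{\rm ed}(Lt)+2\Delta$. Inserting this in \eqref{eq:I1} and using $d\geq3$, we find
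$$2H_{\rm v}(t)-H_{\rm ed}(Lt)\leq\frac{4(d-1)\Delta+2\eta}{d-2}\leq8\Delta+2\eta.$$
Then \eqref{eq:I2} and \eqref{eq:I3} yield $\bar\alpha\leq4d\Delta+(d+1)\eta$ and $\bar\beta\leq8\Delta+3\eta$. By Lemma \ref{le:slack},
$$\kappa H_{\rm v}(t)\leq\bar\alpha+\bar\beta\leq7d(\Delta+\eta).$$
With $c=\kappa/(7d)$, we have proved that
$$H_{\rm v}(Lt)\leq(1-c)H_{\rm v}(t)+\eta\qquad\text{for all }t\geq\epsilon^{1/4}.$$

Iterate this $j=\lfloor\ln(1/\epsilon)/(4\ln L)\rfloor$ times, starting from $t=\epsilon^{1/4}$. The function $H_{\rm v}(t)=\frac12\tau(\ln(1+X/t^2))$ is non-increasing, and $0\leq X\leq1$. Hence
$$\frac{\ln2}{2}\,\tau(X)\leq H_{\rm v}(1)\leq\frac{(1-c)^j}{2}\ln(1+\epsilon^{-1/2})+\frac{d\sqrt\epsilon}{c}.$$
The theorem follows with $\gamma=c/(5\ln L)$.
\end{proof}

\section{Applications to random operators and group algebras}\label{sec:appl}

In the first two proofs, we rescale so that $K=1$. We may assume that $I\subset[-1,1]$. By Theorem \ref{th:crit}, it suffices to exclude $\delta$-obstacles at all $\lambda\in[-1,1]$, for a suitable $\delta$.

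The maps $\pi(a)T=U_aTU_a^*$, $a\in A$, define a unitary representation $\pi$ of $F$ on $L^2(\cB)$. Call a representation {\em tempered} if it is weakly contained in the regular one. We use the following classical facts. The mean-zero Koopman representation of a Bernoulli shift is tempered, and so is the permutation representation of an action with amenable stabilizers (see \cite{KT}). Temperedness passes to subgroups and, by Fell's absorption principle, to tensor products with arbitrary unitary representations.

\begin{lemma}\label{le:gap}
Let $\cB_0\subset\cB$ be a $\pi$-invariant von Neumann subalgebra such that $\pi$ is tempered on $L^2(\cB)\ominus L^2(\cB_0)$. If $(k,n)$ is a $\delta$-obstacle, there is a projection $k_0\in\cB_0$ with $\|k-k_0\|_2\leq72\,\delta\|k\|_2$.
\end{lemma}

\begin{proof}
Let $\bar k$ be the conditional expectation of $k$ onto $\cB_0$, and let $k^\circ=k-\bar k$. For $a,b\in A$, we have $\|\pi(a)k^\circ-\pi(b)k^\circ\|_2\leq2\delta\|k\|_2$. By Kesten's formula \cite{K}, the operator $d^{-1}\sum_b\pi(b)$ has norm at most $2\sqrt{d-1}/d\leq17/18$ on a tempered representation. Hence
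$$\|k^\circ\|_2=\|\pi(a)k^\circ\|_2\leq2\delta\|k\|_2+\tfrac{17}{18}\|k^\circ\|_2,$$
that is, $\|k-\bar k\|_2\leq36\,\delta\|k\|_2$. Among projections $q\in\cB$, the quantity $\|\bar k-q\|_2^2=\tau(\bar k^2)+\tau(q(1-2\bar k))$ is minimized by $k_0=\IND_{(1/2,\infty)}(\bar k)\in\cB_0$. Thus $\|\bar k-k_0\|_2\leq\|\bar k-k\|_2$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:anderson}}

Take $\Omega=\Omega_0\times\Omega_V$, where $\Omega_0$ carries $P_0$ and $\Omega_V=\dR^\Gamma$ carries $V$. Let $\cB_0\subset\cB$ consist of the operators which do not depend on $V$. For $f\in L^\infty(\Omega_V)$, let $D_f$ be the diagonal operator with entries $f(x\omega)$, $x\in\Gamma$. The map $f\otimes T\mapsto D_fT$ extends to a unitary from $L^2(\Omega_V)\otimes L^2(\cB_0)$ onto $L^2(\cB)$. The $U_a$ do not depend on $V$, and $U_aD_fU_a^*=D_{f\circ a^{-1}}$. So $\pi$ is the tensor product of the Koopman representation of $\langle A\rangle\simeq F$ on $L^2(\Omega_V)$ with a representation on $L^2(\cB_0)$. It is therefore tempered on the orthogonal complement of $L^2(\cB_0)$.

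Let $(k,n)$ be a $\delta$-obstacle with $\delta\leq1/144$, and put $u=\tau(k)$. We write $T\approx T'$ if $\|T-T'\|_2\leq C_0\delta\sqrt u$ for an absolute constant $C_0$. Lemma \ref{le:gap} gives a projection $k_0\in\cB_0$ with $k_0\approx k$ and $\tau(k_0)\geq u/4$. Fix $a\in A$ and set $n_0=U_a^*k_0U_a\in\cB_0$. Then $n_0\approx n$, so
$$k_0n_0\approx0,\qquad(1-n_0)(h-\lambda)k_0\approx0.$$
Write $h=h_0+\tilde V$, where $\tilde V=V-\dE V_\ee$ and $h_0\in\cB_0$. The component of $(1-n_0)(h-\lambda)k_0$ orthogonal to $L^2(\cB_0)$ is $(1-n_0)\tilde Vk_0$. Since $\|\tilde V\|\leq2$, we obtain
\begin{equation}\label{eq:small}
(1-n_0)\tilde Vk_0\approx0,\qquad k_0\tilde Vk_0=k_0(1-n_0)\tilde Vk_0+k_0n_0\tilde Vk_0\approx0.
\end{equation}

On the other hand, for projections $q,q'\in\cB_0$, independence gives
\begin{equation}\label{eq:var}
\|q\tilde Vq'\|_2^2=\dE\sum_{x\in\Gamma}\tilde V_\ee\,q(\ee,x)\,\tilde V_x\,q'(x,\ee)=\sigma^2\,\dE\big[q(\ee,\ee)\,q'(\ee,\ee)\big].
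\end{equation}
Let $\xi=k_0(\ee,\ee)$ and $\xi'=n_0(\ee,\ee)=k_0(a,a)$. These variables have the same law, so $\dE[\xi\xi']\leq\dE[\xi^2]$. By \eqref{eq:small} and \eqref{eq:var},
$$\frac{\sigma^2u}{4}\leq\sigma^2\,\dE\xi\leq\sigma^2\,\dE[\xi(1-\xi')]+\sigma^2\,\dE[\xi^2]\leq C_1\delta^2u,$$
with $C_1$ absolute. This is impossible if $\delta=c_1\sigma$ for a small absolute constant $c_1>0$. Theorem \ref{th:crit} applies with this $\delta$. \qed

\subsection{Proof of Theorem \ref{th:group}}

Take for $\Omega$ the Bernoulli shift of which $P$ is a factor. The $U_a$ are now scalar multiples of left translations. Hence $\pi$ acts on $L^2(\Omega)\otimes\ell^2(\ker\phi)$ by the shift on the first factor and by conjugation on the second. The orthogonal complement of the scalars is
$$\big(L^2_0(\Omega)\otimes\ell^2(\ker\phi)\big)\oplus\ell^2(\ker\phi\setminus\{\ee\}).$$
The first summand is tempered as before. The second is tempered by the assumption on centralizers.

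Let $(k,n)$ be a $\delta$-obstacle with $\delta=1/1000$. By Lemma \ref{le:gap} with $\cB_0=\dC$, we have $\|k-k_0\|_2\leq72\,\delta\|k\|_2$ for some $k_0\in\{0,1\}$. Since $k\neq0$, necessarily $k_0=1$. Thus $\|k-1\|_2\leq72\delta$ and $\|n-1\|_2\leq73\delta$. It follows that $\|kn\|_2\geq1-145\delta>\delta$, a contradiction. \qed

\subsection{Proof of Theorem \ref{th:example}}

Let $D_\infty=\langle s,t\mid s^2=t^2=\ee\rangle$, and let $\ell$ be the lamp at the origin in $\dZ_2\wr D_\infty$. Let $a,b$ generate $F_2$. In $F_2\times(\dZ_2\wr D_\infty)$, put
$$A=\{as,\ a^{-1}s,\ bs,\ b^{-1}s\},\qquad S=A\cup\{t,\ \ell t\ell\},$$
and let $\Gamma$ be the subgroup generated by $S$. The projection onto $F_2$ shows that $(\Gamma,S)$ is $A$-branching. Define
$$p=(a+a^{-1}+b+b^{-1})\,s+\tfrac54\,t+\tfrac34\,\ell t\ell.$$
Its spectral measure can be computed in the ambient product group.

We diagonalize $a+a^{-1}+b+b^{-1}$ and take the Fourier transform in the lamps, which turns $\ell$ into multiplication by i.i.d.\ uniform signs on $D_\infty$. The Cayley graph of $D_\infty$ is a line on which $s$ and $t$ alternate. We find that $\mu_p$ is the average over $\theta$ of the density of states of the Jacobi matrix $J_\theta$ on $\dZ$ with zero diagonal, weight $\theta$ on $\{2j,2j+1\}$ and weight $w_j$ on $\{2j+1,2j+2\}$. Here the $w_j$ are i.i.d.\ and uniform on $\{1/2,2\}$. The parameter $\theta$ follows the Kesten law of the $4$-regular tree \cite{K}, whose density is continuous and positive at $1$.

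Let $M$ be a large integer and assume $|\ln\theta|\leq1/M$. A solution of $J_\theta\psi=0$ is given by $\psi=0$ on odd sites and $\psi(2j+2)=-\theta\psi(2j)/w_j$. The sequence $\ln|\psi(2j)|$ is a random walk with steps $\ln\theta\pm\ln2$. Normalize $\psi(2M^2)=1$. The drift over $M^2$ steps is at most $M$. By the central limit theorem, the event
$$|\psi(0)|\leq e^{-M}\quad\text{and}\quad|\psi(4M^2)|\leq e^{-M}$$
has probability at least some $c_0>0$, independent of $M$ and $\theta$. On this event, the restriction $\psi'$ of $\psi$ to $[0,4M^2]$ satisfies $\|J_\theta\psi'\|\leq5e^{-M}\|\psi'\|$, and $J_\theta\psi'$ is supported on $\{-1,4M^2+1\}$.

Repeat this construction on the translates of the interval by multiples of $4M^2+4$. The resulting vectors have disjoint supports, and so do their images under $J_\theta$. By the law of large numbers and the min-max principle in large boxes, the density of states of $J_\theta$ gives mass at least $c_0/(4M^2+4)$ to $[-5e^{-M},5e^{-M}]$. The admissible values of $\theta$ have probability of order $1/M$. Hence $\mu_p([-5e^{-M},5e^{-M}])\geq cM^{-3}$ for all large $M$, which proves the theorem. \qed

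\end{document}
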